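\documentclass{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}

\title{Projective bundles maximize the entropy of K\"ahler-Ricci flow singularities}
\author{Claude}
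\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider an arbitrary finite time singularity of the K\"ahler-Ricci flow on a compact K\"ahler manifold. We prove that the Gaussian density along a contracted fiber of dimension $r$ is at most $(r+1)^r/(r!\,e^r)$, the density of $\PP^r$, and that equality forces the contraction to be a $\PP^r$-bundle near that fiber. Hence the entropy of the initial metric bounds the dimensions of the fibers, independently of the dimension of the manifold. Another consequence is that the Fubini-Study metric has the largest Perelman entropy among anticanonical K\"ahler metrics on all Fano manifolds of a given dimension. The method also extends Fujita's volume bound to Bakry-\'Emery Ricci curvature.
\end{abstract}

\section{Introduction}

The singularity analysis of Hamilton's Ricci flow \cite{Ham} rests on Perelman's entropy \cite{P}. The entropy increases along the flow, and its limit at a singular point is the logarithm of the Gaussian density of that point \cite{CHI}. An upper bound for the density of a given kind of singularity therefore restricts the initial metrics which can produce it.

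For the K\"ahler-Ricci flow \cite{Cao}, the analytic minimal model program of Song-Tian \cite{ST} predicts that a finite time singularity carries out a contraction of Mori's theory. Blow-downs were treated by Song-Weinkove \cite{SW} and projective bundles by Song-Sz\'ekelyhidi-Weinkove \cite{SSW}. Fu-Zhang \cite{FZ} treated certain other Fano bundles, and pointed to general fibers with varying complex structure as the next problem. After the work of Jian-Song-Tian \cite{JST}, Jian-Song studied general Fano bundles \cite{JS1,JS2} and then all finite time singularities \cite{JS3,JS4}. They proved Type I bounds for the scalar curvature and the fiber diameters, as well as Gromov-Hausdorff convergence to the base. They also showed that the blow-up limits are shrinking solitons on normal varieties.

These solitons may be singular, and they are not classified. In this article we ask what their density says about the contraction. We find the sharp relation between the density and the dimension of the fiber, and we show that only projective bundles can be extremal.

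Let $(X,\omega_0)$ be a compact connected K\"ahler manifold of complex dimension $n$. Suppose that the solution of
\begin{equation}\label{KRF}
\frac{\partial}{\partial t}\omega=-\Ric(\omega),\qquad \omega(0)=\omega_0,
\end{equation}
has maximal existence time $T<\infty$. We assume that
\begin{equation}\label{class}
[\omega_0]-2\pi Tc_1(X)=[\Phi^*\omega_Y],
\end{equation}
where $\Phi:X\to Y$ is a surjective holomorphic map with connected fibers onto a normal compact K\"ahler space $(Y,\omega_Y)$. Such a map always exists, by Kawamata's base point free theorem for rational classes and by Hacon-Xie \cite{HX} in general; see \cite[Section 1]{JS4}.

For $t_0<t<T$, let $\nu_{x,t;t_0}$ be the conjugate heat kernel measure. Thus $v(x,t)=\int v(\cdot,t_0)\,d\nu_{x,t;t_0}$ for every solution of $\partial_tv=\Delta v$. By Lemma \ref{kernel} below, for $x\in\Phi^{-1}(y)$ these measures converge smoothly as $t\to T$ to a measure $\nu_{y;t_0}$ which does not depend on $x$.

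\begin{definition}[Gaussian density]
Write $\nu_{y;T-\tau}=(2\pi\tau)^{-n}e^{-f}\,\omega(T-\tau)^n/n!$. The Nash entropy and the Gaussian density at $y\in Y$ are
$$\cN_y(\tau)=\int_Xf\,d\nu_{y;T-\tau}-n,\qquad \Theta(y)=\lim_{\tau\to0}e^{\cN_y(\tau)}.$$
\end{definition}

\begin{remark}
The Nash entropy based at a point $(x,t)$ is nonpositive, nonincreasing in $\tau$, and not smaller than Perelman's $\mathcal W$-functional of the heat kernel \cite[Proposition 5.2]{Bam}. These properties pass to the limit $t\to T$. So $\Theta(y)$ exists, and Perelman's $\mu$-functional satisfies
\begin{equation}\label{mu}
\mu(\omega_0,T)\leq\cN_y(\tau)\leq\log\Theta(y)\leq0.
\end{equation}
\end{remark}

\begin{remark}\label{model}
Let $\omega_{FS}$ be the Fubini-Study metric with $\Ric(\omega_{FS})=\omega_{FS}$. Take the product of $(\PP^r,(T-t)\omega_{FS})$ with a flow on a manifold $Y$ which exists past time $T$. At every point of $Y$ its density is
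$$\Theta_r:=\frac{(r+1)^r}{r!\,e^r}.$$
The numbers $\Theta_r$ are strictly decreasing, and Stirling's formula gives $\Theta_r<e/\sqrt{2\pi(r+1)}$.
\end{remark}

Our main result is that no contraction with an $r$-dimensional fiber has larger density than this example.

\begin{theorem}\label{Main1}
Let $\omega(t)$ be a solution of (\ref{KRF}) satisfying (\ref{class}). Let $y\in Y$, and suppose that $r=\dim\Phi^{-1}(y)\geq1$. Then
\begin{itemize}
\item[(1)] $\Theta(y)\leq\Theta_r$;
\item[(2)] if $\Theta(y)=\Theta_r$, then $Y$ is smooth at $y$ and $\Phi$ is a holomorphic $\PP^r$-bundle over a neighborhood of $y$.
\end{itemize}
\end{theorem}

The fiber may be singular or reducible, and $\Phi$ may be a fibration, a divisorial contraction or a small contraction. The bound is attained for all $1\leq r\leq n$ by Remark \ref{model}. We do not prove that every flow on a projective bundle attains it; for the blow-up limits of such flows see \cite{JS1,JS2}. Combining the theorem with (\ref{mu}), we get a bound in which $n$ does not appear.

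\begin{corollary}
For every $y\in Y$,
$$\dim\Phi^{-1}(y)+1<\frac{e^2}{2\pi}\,e^{-2\mu(\omega_0,T)}.$$
\end{corollary}

This is special to K\"ahler geometry, since the densities of the round spheres stay bounded away from zero as the dimension grows. When $Y$ is a point, we obtain the following.

\begin{theorem}\label{Main2}
Let $X$ be a Fano manifold of dimension $n$ and let $\omega\in2\pi c_1(X)$ be a K\"ahler metric. Then
$$\mu(\omega,1)\leq\log\Theta_n,$$
with equality if and only if $(X,\omega)$ is holomorphically isometric to $(\PP^n,\omega_{FS})$. If $X\not\cong\PP^n$, then the supremum of $\mu(\cdot,1)$ over $2\pi c_1(X)$ is strictly less than $\log\Theta_n$.
\end{theorem}

The same method proves a comparison theorem for any K\"ahler class.

\begin{theorem}\label{Main3}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$. Let $f$ be a smooth function with $\Ric(\omega)+\ddb f\geq\omega$, normalized by $\int_Xfe^{-f}\omega^n=0$. Then
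$$\int_Xe^{-f}\omega^n\leq(2\pi)^n(n+1)^n=\int_{\PP^n}\omega_{FS}^n.$$
\end{theorem}

For a K\"ahler-Einstein metric, Theorem \ref{Main2} is Fujita's theorem \cite{Fuj} that $c_1(X)^n\leq(n+1)^n$, with equality only for $\PP^n$. An earlier case is due to Berman-Berndtsson \cite{BB}. For constant $f$, Theorem \ref{Main3} is due to K. Zhang \cite{ZhK}; see \cite{LMZ} for the next largest volume. As far as we know, both theorems are new even for K\"ahler-Ricci solitons. They do not follow from a volume bound: the toric fourfold $\PP(\mathcal O_{\PP^3}\oplus\mathcal O_{\PP^3}(3))$ carries a soliton and has $c_1^4=800>5^4$. In the opposite direction, J. Zhang \cite{ZhJ} has bounded the entropy of smooth K\"ahler-Ricci shrinkers from below in terms of the dimension.

The idea of bounding entropy from above by degenerations goes back to He \cite{He} and Dervan-Sz\'ekelyhidi \cite{DS}. The optimal degeneration of a Fano variety was studied by Han-Li \cite{HL} and Blum-Liu-Xu-Zhuang \cite{BLXZ}, and its version for contractions by Sun-Zhang \cite{SZ} and Han-Miao-Qi-Wang-Zhang \cite{HMQWZ}. From \cite{BLXZ} we borrow the idea of convexity along segments of filtrations.

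Fujita's proof counts jets at one point. Once the measure is no longer uniform, this count gives only $\Theta\leq1$. We use all points of the fiber together. The limit potential of the flow at $y$ is a convex functional of the initial potential, by Berman's positivity theorem \cite{Ber}, and this allows us to average the vanishing orders at different points. We then compare a nearly optimal average with the vanishing order at one more general point. Differentiating in that point, as in Ein-K\"uchle-Lazarsfeld \cite{EKL}, shows that the associated Gibbs weights increase in the directions of the fiber. Under this constraint the extremal distribution is uniform on a simplex, which is the case of $\PP^r$. The proof uses neither curvature bounds nor blow-up limits.

Throughout, $\Delta={\rm tr}_\omega\ddb$, and $\mu(\omega,\tau)$ is the $\mu$-functional of the metric $2\omega(\cdot,J\cdot)$. We write $\NN=\{0,1,\dots\}$ and $\RR_+=[0,\infty)$. For $u\in\RR^n_+$ we put $|u|=\sum u_i$. The standard basis of $\RR^n$ is $\be_1,\dots,\be_n$, and $\one=\sum\be_i$.

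In Section 2 we construct the convex functional. Section 3 contains the estimate for filtrations. We prove part (1) of Theorem \ref{Main1} in Section 4 and part (2) in Section 5. Section 6 proves Theorems \ref{Main2} and \ref{Main3}.

\section{\textbf{The Main Estimates}}

In this section we attach to $y\in Y$ a functional $\Lambda$ on K\"ahler potentials. We show that it is convex, that its derivative is the heat kernel measure at $y$, and that it grows slowly along rays centered on the fiber.

After a parabolic rescaling we may take $T=1$. Put $F=\Phi^{-1}(y)$, $\theta=\Phi^*\omega_Y$ and $\hat\omega_t=(1-t)\omega_0+t\theta$. Choose a smooth volume form $\Omega$ with $-\ddb\log\Omega=\omega_0-\theta$. Let $\mathcal H$ be the set of smooth functions $\psi$ with $\omega_0+\ddb\psi>0$. For $\psi\in\mathcal H$, let $\varphi^\psi$ solve
\begin{equation}\label{MA}
\frac{\partial\varphi}{\partial t}=\log\frac{(\hat\omega_t+\ddb\varphi)^n}{\Omega},\qquad\varphi(0)=\psi.
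\end{equation}
Then $\hat\omega_t+\ddb\varphi^\psi$ is the K\"ahler-Ricci flow starting at $\omega_0+\ddb\psi$. It exists on $[0,1)$ by \cite{TZ}. For the following standard estimates see \cite[Lemma 2.1]{FZ}, and \cite[Proposition 2.1]{JS4} when $Y$ is singular.\begin{lemma}\label{standard}
For each $\psi\in\mathcal H$ there is $C$ such that $|\varphi^\psi|\leq C$ and $\partial_t\varphi^\psi\leq C$. Moreover, there is $c>0$ such that $\omega(t)\geq c\,\theta$ for all $t\in[0,1)$.
\end{lemma}

It follows that $\varphi^\psi$ converges pointwise as $t\to1$ to a bounded $\theta$-plurisubharmonic function. The limit is constant on $F$, since $F$ is compact and connected and $\theta$ has a potential near $F$ which is constant on $F$. We can therefore define
$$\Lambda(\psi)=\lim_{t\to1}\varphi^\psi(x,t)\qquad\text{for any }x\in F.$$
By the maximum principle,
\begin{equation}\label{monotone}
\psi\leq\psi'+C\quad\Longrightarrow\quad\Lambda(\psi)\leq\Lambda(\psi')+C.
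\end{equation}

A smooth path $\psi_s$ in $\mathcal H$ is a \emph{subgeodesic} if $(x,\zeta)\mapsto\psi_{\zeta+\bar\zeta}(x)$ is $\omega_0$-plurisubharmonic in both variables. Equivalently, $\partial_s^2\psi_s\geq|\partial(\partial_s\psi_s)|^2$, with the norm taken in $\omega_0+\ddb\psi_s$. The next lemma is a case of Berman's theorem \cite{Ber}. We include the short proof.

\begin{lemma}\label{convex}
If $\psi_s$ is a subgeodesic, then $s\mapsto\varphi^{\psi_s}(x,t)$ is convex for all $x\in X$ and $t<1$. Hence $\Lambda(\psi_s)$ is convex in $s$.
\end{lemma}
\begin{proof}
Write $\varphi=\varphi^{\psi_s}$ and $v=\partial_s\varphi$, and let $\Box=\partial_t-\Delta$ be the heat operator of the flow with parameter $s$. Differentiating (\ref{MA}) and using the Bochner formula, we get
\begin{equation}\label{evol}
\Box v=0,\qquad\Box\,\partial_s^2\varphi=-|\nabla\overline\nabla v|^2,\qquad
\Box|\partial v|^2=-|\nabla\overline\nabla v|^2-|\nabla\nabla v|^2.
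\end{equation}
So $\Box(\partial_s^2\varphi-|\partial v|^2)\geq0$. This quantity is nonnegative at $t=0$, hence for all $t$.
\end{proof}

\begin{lemma}\label{kernel}
\quad
\begin{enumerate}
\item For $t_0<1$ and $x\in F$, the measures $\nu_{x,t;t_0}$ converge in $C^\infty$ as $t\to1$ to a smooth positive probability measure $\nu_{y;t_0}$, which is independent of $x$.
\item If $\psi_s$, $s\geq0$, is a subgeodesic with $\psi_0=0$, then for every $s>0$
$$\int_X\partial_s\psi_s|_{s=0}\,d\nu_{y;0}\leq\frac{\Lambda(\psi_s)-\Lambda(0)}{s}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\eta\in C^\infty(X)$. For large $C$, the path $s\eta+Cs^2$ is a subgeodesic near $s=0$. Lemma \ref{convex} then gives $\partial_s^2\varphi^{s\eta}\geq-2C$, and the second equation in (\ref{evol}) gives $\partial_s^2\varphi^{s\eta}\leq0$. By the first equation in (\ref{evol}), $\partial_s\varphi^{s\eta}(x,t)|_{s=0}=\int\eta\,d\nu_{x,t;0}$. Thus for small $s>0$, uniformly in $x$ and $t$,
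$$\Big|\int_X\eta\,d\nu_{x,t;0}-\frac{\varphi^{s\eta}(x,t)-\varphi^0(x,t)}{s}\Big|\leq Cs.$$
Let $t\to1$ and then $s\to0$. We see that $\nu_{x,t;0}$ has a weak limit which is independent of $x\in F$. Restarting the flow, we get the same conclusion at every time $t_0$. Now fix $t_1\in(t_0,1)$. We have
$$\nu_{x,t;t_0}=\int_X\nu_{x_1,t_1;t_0}\,d\nu_{x,t;t_1}(x_1),$$
and the density of $\nu_{x_1,t_1;t_0}$ is smooth and positive in both variables. This proves (1).

For (2), convexity gives $\int\partial_s\psi_s|_{s=0}\,d\nu_{x,t;0}\leq(\varphi^{\psi_s}(x,t)-\varphi^0(x,t))/s$. Let $t\to1$.
\end{proof}

For $p\in X$, fix a smooth function $d_p$ on $X$ which is positive away from $p$, and which near $p$ equals $\sum|x_i|^2$ in holomorphic coordinates centered at $p$.

\begin{lemma}\label{barrier}
Let $p\in F$ and $M>0$. Suppose that $\psi_s\in\mathcal H$ satisfies $\psi_s\leq C+M\log(1+e^sd_p)$ for all $s\geq0$. Then $\Lambda(\psi_s)\leq ns+C'$, with $C'$ independent of $s$.
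\end{lemma}
\begin{proof}
Put $b_s=C+M\log(1+e^sd_p)$. Then $\hat\omega_t+\ddb b_s\leq C_1e^s\omega_0$, with $C_1$ independent of $s$ and $t$. So at a spatial maximum of $\varphi^{\psi_s}-b_s$ we have $\partial_t\varphi^{\psi_s}\leq ns+C_2$. The maximum principle gives $\varphi^{\psi_s}\leq b_s+(ns+C_2)t$. Evaluate this at $p$, where $b_s=C$.
\end{proof}

\section{\textbf{Filtrations At A General Point}}

In this section we prove the estimate which produces the constant $\Theta_r$. It concerns only a finite dimensional space of holomorphic functions.

Let $1\leq r\leq n$, and split vectors as $x=(x',x'')$, with $r$ and $n-r$ components. Let $D=D'\times D''\subset\CC^n$ be a polydisc centered at $0$, and identify $D'$ with $D'\times\{0\}$.

\subsection{Staircases}
Order $\NN^n$ lexicographically by $(|\alpha|,\alpha_1,\dots,\alpha_n)$. This order is compatible with addition, and each element has finitely many predecessors. The \emph{leading exponent} at $p$ of a nonzero holomorphic function is the smallest $\alpha$ which occurs in its Taylor series at $p$. For a space $W$ of holomorphic functions on $D$, let $\Gamma_p(W)$ be the set of leading exponents at $p$ of its nonzero elements. If $\dim W<\infty$, then $\Gamma_p(W)$ has $\dim W$ elements.

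A finite set $\Gamma\subset\NN^n$ is a \emph{staircase} if $\alpha-\be_i\in\Gamma$ whenever $\alpha\in\Gamma$, $i\leq r$ and $\alpha_i>0$. The next lemma is the classical Wronskian argument.

\begin{lemma}\label{generic}
If $\dim W<\infty$, there is a staircase $\Gamma(W)$ such that $\Gamma_p(W)=\Gamma(W)$ for all $p\in D'$ outside a proper analytic subset.
\end{lemma}
\begin{proof}
Define holomorphic maps $J_\alpha:D'\to W^*$ by $J_\alpha(p)\sigma=\partial^\alpha\sigma(p)$. Then $\alpha\notin\Gamma_p(W)$ if and only if $J_\alpha(p)$ lies in the span of the $J_\beta(p)$ with $\beta<\alpha$.

Let $\Gamma(W)$ be the set of $\alpha$ for which $J_\alpha$ is not a combination of the $J_\beta$, $\beta<\alpha$, with meromorphic coefficients. The $J_\alpha$ with $\alpha\in\Gamma(W)$ form a basis over the field of meromorphic functions on $D'$. At a point $p$ where their determinant is nonzero, Cramer's rule gives $\Gamma_p(W)\subset\Gamma(W)$. The two sets have the same cardinality, so they are equal.

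Suppose that $\alpha\notin\Gamma(W)$, say $J_\alpha=\sum_{\beta<\alpha}c_\beta J_\beta$. For $i\leq r$ we can differentiate along $D'$ and get
$$J_{\alpha+\be_i}=\sum_{\beta<\alpha}\big((\partial_ic_\beta)J_\beta+c_\beta J_{\beta+\be_i}\big).$$
Hence $\alpha+\be_i\notin\Gamma(W)$. So $\Gamma(W)$ is a staircase.
\end{proof}

Let $\Sigma=\{\vartheta\in\RR^r_+:|\vartheta|=1\}$. Write $u'=\varrho\vartheta$, so that $du'=\varrho^{r-1}d\varrho\,d\vartheta$ and $\int_\Sigma d\vartheta=1/(r-1)!$. For a staircase $\Gamma$ and an integer $k\geq1$, put
$$S=\bigcup_{\alpha\in\Gamma}\frac1k\big(\alpha+[0,1)^n\big).$$
For each $(\vartheta,u'')$, the set of $\varrho\geq0$ with $(\varrho\vartheta,u'')\in S$ is an interval $[0,R(\vartheta,u''))$, possibly empty. Define
\begin{equation}\label{Ik}
I_k(\Gamma)=\int_{\RR_+^{n-r}}\int_\Sigma e^{-|u''|}\,H\big(R(\vartheta,u'')\big)\,d\vartheta\,du'',\qquad H(R)=\frac{R^r}{r}\,e^{-\frac{rR}{r+1}}.
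\end{equation}
The function $H$ is strictly increasing on $[0,r+1]$ and has its maximum at $r+1$. Hence
\begin{equation}\label{Ibound}
I_k(\Gamma)\leq\frac{H(r+1)}{(r-1)!}=\Theta_r.
\end{equation}

\begin{lemma}\label{radial}
Let $\Gamma$ be a staircase, and let $a:\Gamma\to\RR$ be nonincreasing in each of the first $r$ variables. Then
$$\sum_{\alpha\in\Gamma}e^{-a_\alpha}\Big(1-\frac nk+a_\alpha-\frac{|\alpha|}k\Big)\leq k^nI_k(\Gamma).$$
\end{lemma}
\begin{proof}
Regard $a$ as a function on $S$ which is constant on each cube. On the cube of $\alpha$ we have $|u|\leq(|\alpha|+n)/k$. So the left side is at most $k^n\int_Se^{-a}(1+a-|u|)\,du$.

Fix $(\vartheta,u'')$, and let $dm=\varrho^{r-1}d\varrho$ on $[0,R)$. The $m$-average of $\varrho$ is $rR/(r+1)$, and $e^{-a}$ is nondecreasing in $\varrho$. By Chebyshev's integral inequality,
$$\int\varrho\,e^{-a}\,dm\geq\frac{rR}{r+1}\int e^{-a}\,dm.$$
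Put $c=rR/(r+1)+|u''|$. Since $e^{-a}(1+a-c)\leq e^{-c}$, we obtain
$$\int e^{-a}(1+a-\varrho-|u''|)\,dm\leq\int e^{-a}(1+a-c)\,dm\leq e^{-c}\,\frac{R^r}r=e^{-|u''|}H(R).$$
Now integrate in $(\vartheta,u'')$.
\end{proof}

\subsection{Averaging orders of vanishing}
Let $V$ be a space of holomorphic functions on $D$ of dimension $N<\infty$. Fix $M>0$ and an integer $k>n$. A \emph{weight} is a function $w:V\to[0,M]$ such that $V_a=\{w\geq a\}$ is a linear subspace for every $a\in[0,M]$. For example, each $p\in D'$ gives the weight
$$w_p(\sigma)=\min\{\ord_p(\sigma)/k,\ M\}.$$
A basis $\sigma_1,\dots,\sigma_N$ is \emph{adapted} to $w$ if every $V_a$ is spanned by the $\sigma_i$ which it contains. The sum
$$P(w)=\sum_ie^{-w(\sigma_i)}$$
does not depend on the adapted basis.

Given a basis adapted to both $w$ and $w'$, and $\lambda\in[0,1]$, let $w^\lambda$ be the weight to which this basis is adapted and for which $w^\lambda(\sigma_i)=(1-\lambda)w(\sigma_i)+\lambda w'(\sigma_i)$. We call a set of weights \emph{convex} if it contains every such $w^\lambda$ whenever it contains $w$ and $w'$.

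\begin{proposition}\label{average}
Let $\cC$ be a convex set of weights which contains $w_p$ for all $p\in D'$. Let $\Gamma$ be the staircase $\{\alpha\in\Gamma(V):|\alpha|\leq Mk\}$. Then
$$\Big(1-\frac nk\Big)\inf_{\cC}P\leq k^nI_k(\Gamma)+Ne^{-M}.$$
\end{proposition}
\begin{proof}
Let $w\in\cC$. There are only finitely many distinct subspaces $V_a$. Choose $p\in D'$ with $\Gamma_p(V_a)=\Gamma(V_a)$ for all of them. For each $\alpha\in\Gamma(V)$, choose $\sigma_\alpha$ with leading exponent $\alpha$ at $p$ and with $a_\alpha=w(\sigma_\alpha)$ as large as possible. Then
$$\{\alpha:a_\alpha\geq a\}=\Gamma(V_a).$$
By counting dimensions, the $\sigma_\alpha$ form a basis adapted to $w$. By Lemma \ref{generic}, $a_\alpha$ is nonincreasing in the first $r$ variables. The same basis is adapted to $w_p$, with values $b_\alpha=\min\{|\alpha|/k,M\}$.

Let $w^\lambda\in\cC$ be the segment from $w$ to $w_p$, and put $z(\lambda)=P(w^\lambda)$. Then $z''\leq NM^2$ and
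$$z(0)+z'(0)=\sum_{\alpha\in\Gamma(V)}e^{-a_\alpha}(1+a_\alpha-b_\alpha).$$
Each term with $\alpha\notin\Gamma$ has $b_\alpha=M$, so it is at most $e^{-M}$. We apply Lemma \ref{radial} to the other terms. With $A=k^nI_k(\Gamma)+Ne^{-M}$, this gives $z'(0)\leq A-(1-n/k)P(w)$. Therefore
$$\inf_\cC P\leq z(\lambda)\leq P(w)+\lambda\Big(A-\Big(1-\frac nk\Big)P(w)\Big)+\frac{\lambda^2}2NM^2.$$
The number $A$ does not depend on $w$. Let $P(w)\to\inf_\cC P$, divide by $\lambda$, and let $\lambda\to0$.
\end{proof}

\section{\textbf{The Upper Bound For The Density}}

In this section we prove part (1) of Theorem \ref{Main1}, in a more precise form which is needed for the case of equality.

Let $Z$ be an irreducible component of $F=\Phi^{-1}(y)$ of dimension $r$. Choose a connected neighborhood $U$ of $y$ which embeds as a closed analytic subset of a ball $\{|z|<2\}$ in some $\CC^l$, with $y=0$. We may assume that $\omega_Y=\ddb\rho$ on $U$, where $\rho$ is smooth and strictly plurisubharmonic on the ball. The manifold $X_U=\Phi^{-1}(U)$ is connected, K\"ahler and weakly pseudoconvex. In particular it has a complete K\"ahler metric \cite{Dem}. Put
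$$L=K_X^{-1},\qquad\cR_k=H^0(X_U,L^k).$$
Choose a coordinate polydisc $D\subset X_U$ with $Z\cap D=D'$, and trivialize $L$ over $D$. Then $\cR_k$ is a space of holomorphic functions on $D$, and Section 3 applies.

\begin{proposition}\label{refined}
Suppose that $I_k(\Gamma)\leq I_0$ for all large $k$, all finite dimensional $V\subset\cR_k$ and all staircases $\Gamma\subset\Gamma(V)$. Then $\Theta(y)\leq I_0$.
\end{proposition}

By (\ref{Ibound}) we can always take $I_0=\Theta_r$. So the proposition implies part (1) of Theorem \ref{Main1}.

\subsection{Key Estimates}
We turn weights into rays of potentials. Since the sections are defined only near $F$, we first prepare a gluing. Regard $z$ as a function on $X_U$, and put $X'=\{|z|\leq1\}$. Let
$$q=\chi(|z|)\log|z|^2,$$
where $0\leq\chi\leq1$ is smooth, equal to $1$ near $0$, and zero on $[3/4,\infty)$. Extend $q$ by zero to $X$.

Let $\mathrm m(a,b)$ be a regularized maximum. It is smooth, convex and nondecreasing in each variable, it satisfies $\mathrm m(a+c,b+c)=\mathrm m(a,b)+c$, and it equals $\max(a,b)$ when $|a-b|\geq1/2$. We set $\mathrm m(a,-\infty)=a$, which covers the case where $Y$ is a point. The function $q_0=\mathrm m(-1,q)$ is smooth on $X$. There is $C_0$ with $\ddb q\geq-C_0\theta$ and $\ddb q_0\leq C_0\theta$. By Lemma \ref{standard}, $C_0\theta\leq C_1\omega(t)$ for all $t<T$.

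Fix $\epsilon\in(0,1/2)$ and $\tau\in(0,T)$. Put
$$\omega=\tau^{-1}\omega(T-\tau),\qquad M=\frac{\epsilon}{4C_1\tau}.$$
Then
\begin{equation}\label{qbound}
M\ddb q\geq-\frac\epsilon4\omega,\qquad M\ddb q_0\leq\frac\epsilon4\omega.
\end{equation}
The flow starting at $\omega$ is a rescaling of the original one and has singular time $1$. In this section, $\mathcal H$ and $\Lambda$ refer to this flow. Its measure at time $0$ is
$$\nu=\nu_{y;T-\tau}=(2\pi)^{-n}e^{-f}\omega^n/n!.$$

We have $[\omega]=2\pi c_1(X)+\tau^{-1}[\theta]$, and $\theta$ has a potential on $X_U$. So on $X_U$ we can write $\omega=-\ddb\log\Omega_\tau$ for a smooth volume form $\Omega_\tau$. This volume form is also a Hermitian metric on $L$, and we use it for all pointwise norms.

Let $H_k\subset\cR_k$ be the Hilbert space with norm $\int_{X_U}|\sigma|^2\Omega_\tau$. Let $B_k$ be its Bergman function, the sum of $|\sigma|^2$ over an orthonormal basis. Since $L^k=K_X\otimes L^{k+1}$, the Bergman kernel expansion for adjoint bundles on complete K\"ahler manifolds \cite{HM} gives
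\begin{equation}\label{Bergman}
B_k\,\Omega_\tau=\Big(\frac k{2\pi}\Big)^n\frac{\omega^n}{n!}\,\big(1+O(k^{-1})\big)\qquad\text{in }C^2\text{ on compact subsets of }X_U.
\end{equation}
Take $k>n$ so large that $B_k>0$ and $k^{-1}\ddb\log B_k\leq\frac\epsilon2\omega$ on $X'$.

Let $H_k'\subset H_k$ be the closed subspace of sections which vanish to order at least $Mk$ at every point of $Z$. Let $B'$ be its Bergman function, and let $V$ be its orthogonal complement.

\begin{lemma}\label{dimension}
We have $N=\dim V\leq C(1+M)^nk^n$, where $C$ depends only on $X$ and $Z$.
\end{lemma}
\begin{proof}
If $Z=X$, then $V=H^0(X,L^k)$ and the claim is clear. Otherwise, resolve the blow-up of $X$ along $Z$. We get a smooth compact prime divisor $E$ over $Z$ such that $\ord_E$ is the generic order of vanishing along $Z$. Filtering $H_k$ by $\ord_E$ gives
$$N\leq\sum_{0\leq j<Mk}h^0\big(E,(kL-jE)|_E\big)\leq C\sum_{0\leq j<Mk}(k+j)^{n-1}.\qedhere$$
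\end{proof}

Call a basis $\sigma=(\sigma_i)$ of $V$ \emph{small} if $\sum|\sigma_i|^2+B'\leq B_k$. An orthonormal basis is small, and every basis becomes small after multiplication by a small constant. Given a small basis and real numbers $a=(a_i)$ and $b\geq0$ with $a_i\leq b$, define on $X'$
\begin{equation}\label{uab}
u_{a,b}=\frac{1-\epsilon}k\log\frac{\sum_ie^{ka_i}|\sigma_i|^2+e^{kb}B'}{B_k},\qquad
\psi_{a,b}=M\,\mathrm m\Big(\frac{u_{a,b}}M-1,\ \frac bM+q\Big)-Mq_0.
\end{equation}
Since $u_{a,b}\leq b$, we have $\psi_{a,b}=b$ where $|z|\geq3/4$. We extend $\psi_{a,b}$ by the constant $b$. Near $F$ it equals $u_{a,b}$, so it is smooth on $X$.

\begin{lemma}\label{subgeo}
The functions $\psi_{a,b}$ lie in $\mathcal H$, and they form a subgeodesic along every affine segment of parameters $(a,b)$.
\end{lemma}
\begin{proof}
Parametrize the segment by $\zeta+\bar\zeta$. In a local frame, the numerator in (\ref{uab}) is the sum of the squared moduli of holomorphic functions of $(x,\zeta)$, multiplied by the metric of $L^k$. Hence, in the variables $(x,\zeta)$,
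$$\ddb u_{a,b}\geq-(1-\epsilon)\omega-\tfrac\epsilon2\omega=-(1-\tfrac\epsilon2)\omega.$$
By (\ref{qbound}), the function $b+Mq$ satisfies the same lower bound, and so does the regularized maximum. Subtracting $Mq_0$, we get $\ddb\psi_{a,b}\geq-(1-\frac\epsilon4)\omega$.
\end{proof}

Let $w$ be a weight on $V$ with a small adapted basis. For $s\geq0$, let $\psi^w_s$ be the function $\psi_{a,b}$ with $a_i=sw(\sigma_i)$ and $b=sM$. By Lemmas \ref{convex} and \ref{subgeo}, the slope
$$\kappa(w)=\lim_{s\to\infty}\frac{\Lambda(\psi^w_s)}s$$
exists.

\begin{lemma}\label{slope}
The number $\kappa(w)$ does not depend on the basis. The set $\cC=\{w:\kappa(w)\leq n\}$ is convex and contains $w_p$ for all $p\in D'$.
\end{lemma}
\begin{proof}
An element of one adapted basis is a combination of elements of another whose weights are at least as large. So the corresponding functions $\psi^w_s$ differ by a quantity bounded independently of $s$. The first claim now follows from (\ref{monotone}).

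Take a small basis adapted to $w$ and $w'$. For fixed $s$, the path $\lambda\mapsto\psi_s^{w^\lambda}$ is a subgeodesic by Lemma \ref{subgeo}. Lemma \ref{convex} gives $\kappa(w^\lambda)\leq(1-\lambda)\kappa(w)+\lambda\kappa(w')$. So $\cC$ is convex.

Finally let $w=w_p$. On $X'$ we have $|\sigma_i|^2\leq Cd_p^{\,kw_p(\sigma_i)}$ and $B'\leq Cd_p^{\,kM}$. So the numerator in (\ref{uab}) is at most $C(1+e^sd_p)^{kM}$. Since $z$ vanishes at $p$, we also have $q\leq C+\log d_p$ on $X$. Together these give $\psi_s^{w_p}\leq C+M\log(1+e^sd_p)$. By Lemma \ref{barrier}, $\kappa(w_p)\leq n$.
\end{proof}

Lemma \ref{slope} is where we use that the points $p$ lie in one fiber: a single convex functional $\Lambda$ controls all of them.

\begin{lemma}\label{Gibbs}
There is $C_\tau$, independent of $k$ and $w$, such that every $w\in\cC$ satisfies
$$e^{\cN_y(\tau)}\leq e^{\frac{n\epsilon}{1-\epsilon}}\Big[\Big(1+\frac{C_\tau}k\Big)\frac{P(w)}{k^n}+e^{-M}\int_X\frac{\omega^n}{(2\pi)^nn!}\Big].$$
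\end{lemma}
\begin{proof}
Choose an orthonormal basis adapted to $w$. Then $\psi_0^w=0$. Define
$$G=\frac{\sum_iw(\sigma_i)|\sigma_i|^2+MB'}{B_k}\ \text{ on }X',\qquad G=M\ \text{ on }X\setminus X'.$$
The derivative $\partial_s\psi^w_s|_{s=0}$ is a convex combination of $(1-\epsilon)G$ and $M$, and $G\leq M$. So this derivative is at least $(1-\epsilon)G$. Letting $s\to\infty$ in Lemma \ref{kernel}(2), we obtain
\begin{equation}\label{mean}
\int_XG\,d\nu\leq\frac n{1-\epsilon}.
\end{equation}
By Jensen's inequality for the measure $\nu$,
\begin{equation}\label{Jensen}
\cN_y(\tau)+n-\int_XG\,d\nu=\int_X(f-G)\,d\nu\leq\log\int_Xe^{-G}\frac{\omega^n}{(2\pi)^nn!}.
\end{equation}
On $X'$, the convexity of the exponential function gives
$$e^{-G}\leq\frac{\sum_ie^{-w(\sigma_i)}|\sigma_i|^2}{B_k}+e^{-M}.$$
We integrate this using (\ref{Bergman}) and $\int|\sigma_i|^2\Omega_\tau=1$. The result bounds the last integral in (\ref{Jensen}) by the bracket in the statement. The lemma follows from (\ref{mean}).
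\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition \ref{refined}]
Take the infimum over $\cC$ in Lemma \ref{Gibbs}. By Lemma \ref{slope} we can apply Proposition \ref{average}. Use Lemma \ref{dimension} and $\int_X\omega^n\leq C\tau^{-n}$, and let $k\to\infty$. We obtain
$$e^{\cN_y(\tau)}\leq e^{\frac{n\epsilon}{1-\epsilon}}\Big[I_0+Ce^{-M}\big((1+M)^n+\tau^{-n}\big)\Big],$$
with $C$ independent of $\tau$. Since $M=\epsilon/(4C_1\tau)$, the error term tends to zero as $\tau\to0$. Then let $\epsilon\to0$.
\end{proof}

\section{\textbf{The Case Of Equality}}

In this section we prove part (2) of Theorem \ref{Main1}. We show that equality determines the leading exponents of all pluri-anticanonical sections near the fiber, and that these determine $\Phi$. We keep $Z$, $U$, $D$ and $\cR_k$ from Section 4.

\subsection{The Okounkov body}
For each $k$, the union of the sets $\Gamma(V)$ over all finite dimensional $V\subset\cR_k$ is countable, so it is already the union over countably many $V$. By Lemma \ref{generic}, we can choose one point $p\in D'$ such that
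$$\Gamma(V)\subset\Gamma_k:=\Gamma_p(\cR_k)$$
for all $k$ and all such $V$. Translate the coordinates so that $p=0$. Let $\cK$ be the closed convex hull of $\bigcup_{k\geq1}k^{-1}\Gamma_k$. The corresponding set for the product of $\PP^r$ with a ball is
$$\cK_0=\{u\in\RR^n_+:|u'|\leq r+1\}.$$

\begin{lemma}\label{loss}
If $\cK_0\not\subset\cK$, then $\Theta(y)\leq\Theta_r-c$, where $c>0$ depends only on $\cK$ and $r$.
\end{lemma}
\begin{proof}
Choose a closed ball $Q$ in the interior of $\cK_0$ which is disjoint from $\cK$. If $\Gamma\subset\Gamma_k$ is a staircase, its set $S$ lies within distance $\sqrt n/k$ of $\cK$. So $S$ misses $Q$ for large $k$. On every ray $\varrho\mapsto(\varrho\vartheta,u'')$ which meets $Q$, we then have $R(\vartheta,u'')\leq\max_Q|u'|<r+1$. These rays form a fixed set of positive measure. Thus (\ref{Ik}) gives $I_k(\Gamma)\leq\Theta_r-c$, and we apply Proposition \ref{refined}.
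\end{proof}

Next we show that interior lattice points give sections. The rescaling to a toric metric in the proof is similar to that of Witt Nystr\"om \cite{WN}.

\begin{lemma}\label{lattice}
Let $k\geq0$ and $\alpha\in\NN^n$. If $(\alpha+\one)/(k+1)$ lies in the interior of $\cK$, then $\alpha\in\Gamma_k$.
\end{lemma}
\begin{proof}
After taking powers, we find $m\geq1$ and $\sigma_1,\dots,\sigma_J\in\cR_m$, with leading terms $x^{\alpha^1},\dots,x^{\alpha^J}$, such that $(\alpha+\one)/(k+1)$ is interior to the convex hull of the points $\alpha^j/m$.

Let $\gamma_i=1+\eta^i$ with $\eta>0$ small. Then for $\alpha^*\in\{\alpha,\alpha^1,\dots,\alpha^J\}$ and every $\beta\neq\alpha^*$, the number $\gamma\cdot(\beta-\alpha^*)$ is positive if $\beta>\alpha^*$ and negative if $\beta<\alpha^*$. For small $\delta>0$, introduce coordinates $\xi$ by $x_i=\delta^{\gamma_i}\xi_i$. Then $\delta^{-\gamma\cdot\alpha^j}\sigma_j\to\xi^{\alpha^j}$ locally uniformly on $\CC^n$ as $\delta\to0$.

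For a constant $a>0$ to be chosen, the weight
$$\phi_\delta=\frac{k+1}{ma}\log\sum_j\big|\delta^{-\gamma\cdot\alpha^j}\sigma_j\big|^{2a},$$
computed in local frames, defines a singular metric on $L^{k+1}$ over $X_U$ with semipositive curvature. In our frame on $D$, it converges smoothly on compact subsets of $(\CC^*)^n$ to
$$\phi_0=\frac{k+1}{ma}\log\sum_je^{a\,\alpha^j\cdot v},\qquad v_i=\log|\xi_i|^2.$$
The interior point assumption gives $(\alpha+\one)\cdot v-\phi_0\leq-c\|v\|$, with $c>0$ independent of $a$. The Hessian of $\phi_0$ in $v$ is a positive multiple of the covariance matrix of the $\alpha^j$, for probabilities proportional to $e^{a\alpha^j\cdot v}$. Since the $\alpha^j$ affinely span $\RR^n$, this Hessian is at least $c_ae^{-Ca\|v\|}\,\mathrm{Id}$, with $c_a>0$ and with $C$ independent of $a$. Fix $a<c/C$.

Let $\chi_R(v)$ be a cutoff function with gradient bounded independently of $R$, equal to $1$ for $\|v\|\leq R$ and to $0$ for $\|v\|\geq R+1$. Let $\Xi=\xi^\alpha d\xi_1\wedge\dots\wedge d\xi_n$, viewed through our frame as a form with values in $L^{k+1}$. The two bounds above give
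\begin{equation}\label{cutoff}
\int|\overline\partial\chi_R|^2_{\ddb\phi_0}\,|\Xi|^2e^{-\phi_0}\longrightarrow0\qquad\text{as }R\to\infty.
\end{equation}
For fixed $R$ and small $\delta$, the form $\chi_R\Xi$ is smooth and compactly supported in $D$, and $\phi_\delta$ is smooth and strictly plurisubharmonic near its support. The $L^2$ estimate on weakly pseudoconvex K\"ahler manifolds \cite[Th\'eor\`eme 5.1]{Dem} gives a solution of $\overline\partial u=\overline\partial\chi_R\wedge\Xi$ on $X_U$ with
$$\int_{X_U}|u|^2e^{-\phi_\delta}\leq\int|\overline\partial\chi_R|^2_{\ddb\phi_\delta}\,|\Xi|^2e^{-\phi_\delta}.$$
As $\delta\to0$, the right side converges to the integral in (\ref{cutoff}).

The form $\chi_R\Xi-u$ is a holomorphic section of $K_X\otimes L^{k+1}=L^k$. Write it as $g_\delta(\xi)\,d\xi_1\wedge\dots\wedge d\xi_n$. Then $g_\delta(\xi)=\sigma^\delta(x)$ for some $\sigma^\delta\in\cR_k$. If $R$ is large, $g_\delta$ is as close as we like to $\xi^\alpha$ in $L^2(\{\|v\|\leq1\})$ for all small $\delta$. Monomials are orthogonal on this domain. So we can fix $R$ such that, for all small $\delta$, the Taylor coefficients satisfy $|c_\alpha(g_\delta)|\geq1/2$ and $|c_\beta(g_\delta)|\leq1$ for $\beta<\alpha$.

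Suppose that $\alpha\notin\Gamma_k$. Then on $\cR_k$ the Taylor coefficients in $x$ satisfy a fixed relation $c_\alpha=\sum_{\beta<\alpha}\lambda_\beta c_\beta$. Applying it to $\sigma^\delta$, we get
$$c_\alpha(g_\delta)=\sum_{\beta<\alpha}\lambda_\beta\,\delta^{\gamma\cdot(\alpha-\beta)}c_\beta(g_\delta)\longrightarrow0,$$
which is a contradiction.
\end{proof}

\subsection{Recognizing the bundle}
We use the rigidity of projective space: a proper flat family with central fiber $\PP^r$ is trivial over a neighborhood of the central point.

\begin{proposition}\label{bundle}
If $\cK_0\subset\cK$, then $Y$ is smooth at $y$ and $\Phi$ is a $\PP^r$-bundle over a neighborhood of $y$.
\end{proposition}
\begin{proof}
\emph{Step 1: the leading exponents.} Elements of $\cR_0$ are constant on $Z$, so $\be_1\notin\Gamma_0$. By Lemma \ref{lattice}, $\one+\be_1$ is not interior to $\cK$. This point lies in the relative interior of the facet $|u'|=r+1$ of $\cK_0$. So a supporting hyperplane of $\cK$ at this point must be $\{|u'|=r+1\}$, and hence $\cK=\cK_0$.

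If $|\alpha'|\leq k(r+1)$, then $(\alpha+\one)/(k+1)$ is interior to $\cK_0$. Lemma \ref{lattice} now gives
\begin{equation}\label{exponents}
\Gamma_k=\{\alpha\in\NN^n:|\alpha'|\leq k(r+1)\}\quad(k\geq1),\qquad\be_{r+1},\dots,\be_n\in\Gamma_0.
\end{equation}
Choose $g_{r+1},\dots,g_n\in\cR_0$ with these leading exponents, and put $g=(g_{r+1},\dots,g_n)$. Then $g$ vanishes at $p$, hence on $F$. The differentials $dg_j$ are linearly independent at $p$.

\emph{Step 2: the component $Z$.} For $|\alpha'|\leq k(r+1)$, choose $\sigma_{\alpha'}\in\cR_k$ with leading exponent $(\alpha',0)$. By (\ref{exponents}), the products $g^{\alpha''}\sigma_{\alpha'}$ realize every element of $\Gamma_k$. Subtracting leading terms one at a time, we expand any $\sigma\in\cR_k$ at $p$ as a formal series in these products. Since $g$ vanishes on $Z$, the restriction $\sigma|_Z$ is a linear combination of the $\sigma_{\alpha'}|_Z$. So $A_k=\cR_k|_Z$ maps isomorphically onto the space of jets of order $k(r+1)$ of $Z$ at $p$.

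The bundle $L$ is positive on $X_U$, and $U$ is Stein. By relative Serre vanishing and Cartan's Theorem B, $A_k=H^0(Z,L^k)$ for large $k$. Thus $Z=\operatorname{Proj}\bigoplus_kA_k$. The associated graded ring of $\bigoplus_kA_k$ for the order of vanishing at $p$ is
$$\bigoplus_k\CC[x']_{\deg\leq k(r+1)}=\bigoplus_kH^0\big(\PP^r,\mathcal O(k(r+1))\big),$$
which is finitely generated. The Rees construction gives a flat projective family over $\CC$ with fiber $\PP^r$ over $0$ and fiber $Z$ over every other point. By rigidity, $Z\cong\PP^r$. Comparing Hilbert polynomials, we find $L|_Z=\mathcal O(r+1)$.

\emph{Step 3: a neighborhood of $Z$.} By adjunction, the conormal bundle of $Z$ has trivial determinant. The form $dg_{r+1}\wedge\dots\wedge dg_n$ defines a section of this determinant which is nonzero at $p$, hence nowhere zero. So $g$ is a submersion along $Z$, and $Z$ is a connected component of $g^{-1}(0)$. Since $F\subset g^{-1}(0)$ is connected, $F=Z$.

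By rigidity, a neighborhood of $F$ is a product of $\PP^r$ with a ball in $\CC^{n-r}$, and $g$ is the projection to the ball. There $g$ and $\Phi$ have the same fibers, because holomorphic functions are constant on the fibers of both maps. As $Y$ is normal, $g$ descends to a biholomorphism from a neighborhood of $y$ onto the ball.
\end{proof}

\begin{proof}[Proof of (2) in Theorem \ref{Main1}]
If $\Theta(y)=\Theta_r$, then $\cK_0\subset\cK$ by Lemma \ref{loss}. Apply Proposition \ref{bundle}.
\end{proof}

\section{\textbf{Fano Manifolds}}

In this section we prove the two remaining theorems.

\begin{proof}[Proof of Theorem \ref{Main2}]
The flow starting at $\omega$ has $T=1$, and $Y$ is a point. The inequality follows from (\ref{mu}) and Theorem \ref{Main1}. The set $\cK$ of Section 5 can be chosen independently of $\omega$. If $X\not\cong\PP^n$, then Proposition \ref{bundle} and Lemma \ref{loss} give $\mu(\omega,1)\leq\log(\Theta_n-c)$, with $c>0$ independent of $\omega$.

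Suppose that $\mu(\omega,1)=\log\Theta_n$. Then $X\cong\PP^n$. The function $\mu(\omega(t),1-t)$ is nondecreasing, and it is at most $\log\Theta_n$ by the inequality just proved. So it is constant, and $\omega$ is a shrinking K\"ahler-Ricci soliton by Perelman's monotonicity formula \cite{P}. K\"ahler-Ricci solitons on a Fano manifold are unique up to automorphisms \cite{TZhu}, so $\omega$ is a Fubini-Study metric.

Conversely, the potential of a shrinking soliton minimizes the $\mathcal W$-functional \cite{CN}. For $\omega_{FS}$ the potential is constant, and this gives $\mu(\omega_{FS},1)=\log\Theta_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main3}]
Put $W=\int_Xe^{-f}\omega^n$ and $\nu=e^{-f}\omega^n/W$. Write $\nu=(2\pi)^{-n}e^{-\tilde f}\omega^n/n!$. By the normalization of $f$,
$$\cN:=\int_X\tilde f\,d\nu-n=\log\frac W{(2\pi)^nn!\,e^n}.$$
We must show that $e^{\cN}\leq\Theta_n$. We follow Section 4 with $Z=X$, using the functional
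$$\Lambda(\psi)=-\log\int_Xe^{-\psi}\,d\nu.$$

This functional satisfies (\ref{monotone}). If $\psi_s$ is a subgeodesic for $\omega$, then by the curvature assumption the volume forms $e^{-\psi_s}\nu$ define a metric on $K_X^{-1}$ with semipositive curvature in the variables $(x,\zeta)$. By Berndtsson's theorem \cite{Bn}, $\Lambda(\psi_s)$ is convex. The derivative of $\Lambda$ at $0$ is $\nu$, so Lemma \ref{kernel}(2) holds. Lemma \ref{barrier} holds for every $p\in X$, because $\psi_s$ is bounded above on the set $\{d_p\leq e^{-s}\}$, whose measure is at least $ce^{-ns}$.

The manifold $X$ is Fano, so $H^{2,0}(X)=0$. Given $\epsilon\in(0,1/2)$, we can therefore choose a K\"ahler form $\omega'$ with $[\omega']/2\pi$ rational and $(1-\epsilon)\omega\leq\omega'\leq\omega$. For $k$ large and divisible, let $V$ be the space of all holomorphic sections of the $k$-th power of a Hermitian $\mathbb Q$-line bundle with curvature $\omega'$. Use the volume form $\omega'^n/n!$ for its inner product. Then $N\leq Ck^n$, and (\ref{Bergman}) holds with $\omega'$ in place of $\omega$ and $\omega'^n/n!$ in place of $\Omega_\tau$.

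No gluing is needed. We take any $M>0$, and set $B'=0$ and $\psi_{a,b}=u_{a,b}$. Lemmas \ref{subgeo} and \ref{slope} hold with the same proofs. In Lemma \ref{Gibbs}, the bound $\omega^n\leq(1-\epsilon)^{-n}\omega'^n$ introduces a factor $(1-\epsilon)^{-n}$. Apply Proposition \ref{average} with $r=n$, and let $k\to\infty$. We obtain
$$e^{\cN}\leq e^{\frac{n\epsilon}{1-\epsilon}}(1-\epsilon)^{-n}\big(\Theta_n+Ce^{-M}\big),$$
with $C$ independent of $M$. Let $M\to\infty$ and then $\epsilon\to0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bam} Bamler, R., Entropy and heat kernel bounds on a Ricci flow background, arXiv:2008.07093.
\bibitem{Ber} Berman, R., Relative K\"ahler-Ricci flows and their quantization, Anal. PDE 6 (2013), 131-180.
\bibitem{BB} Berman, R. and Berndtsson, B., The volume of K\"ahler-Einstein Fano varieties and convex bodies, J. Reine Angew. Math. 723 (2017), 127-152.
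\bibitem{Bn} Berndtsson, B., Curvature of vector bundles associated to holomorphic fibrations, Ann. of Math. 169 (2009), 531-560.
\bibitem{BLXZ} Blum, H., Liu, Y., Xu, C. and Zhuang, Z., The existence of the K\"ahler-Ricci soliton degeneration, Forum Math. Pi 11 (2023), e9.
\bibitem{Cao} Cao, H.-D., Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds, Invent. Math. 81 (1985), 359-372.
\bibitem{CHI} Cao, H.-D., Hamilton, R. and Ilmanen, T., Gaussian densities and stability for some Ricci solitons, arXiv:math/0404165.
\bibitem{CN} Carrillo, J. and Ni, L., Sharp logarithmic Sobolev inequalities on gradient solitons and applications, Comm. Anal. Geom. 17 (2009), 721-753.
\bibitem{Dem} Demailly, J.-P., Estimations $L^2$ pour l'op\'erateur $\overline\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 457-511.
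\bibitem{DS} Dervan, R. and Sz\'ekelyhidi, G., The K\"ahler-Ricci flow and optimal degenerations, J. Differential Geom. 116 (2020), 187-203.
\bibitem{EKL} Ein, L., K\"uchle, O. and Lazarsfeld, R., Local positivity of ample line bundles, J. Differential Geom. 42 (1995), 193-219.
\bibitem{FZ} Fu, X. and Zhang, S., The K\"ahler-Ricci flow on Fano bundles, arXiv:1610.03366.
\bibitem{Fuj} Fujita, K., Optimal bounds for the volumes of K\"ahler-Einstein Fano manifolds, Amer. J. Math. 140 (2018), 391-414.
\bibitem{HX} Hacon, C. and Xie, L., preprint on the transcendental base point free theorem, Theorem 1.4, as quoted in \cite[Section 1]{JS4}.
\bibitem{Ham} Hamilton, R., Three-manifolds with positive Ricci curvature, J. Differential Geom. 17 (1982), 255-306.
\bibitem{HL} Han, J. and Li, C., Algebraic uniqueness of K\"ahler-Ricci flow limits and optimal degenerations of Fano varieties, Geom. Topol. 28 (2024), 539-592.
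\bibitem{HMQWZ} Han, J., Miao, M., Qi, L., Wang, L. and Zhang, T., Stable degenerations of log Fano fibration germs, arXiv:2603.09269.
\bibitem{He} He, W., $\mathcal F$-functional and geodesic stability, arXiv:1208.1020.
\bibitem{HM} Hsiao, C.-Y. and Marinescu, G., Asymptotics of spectral function of lower energy forms and Bergman kernel of semi-positive and big line bundles, Comm. Anal. Geom. 22 (2014), 1-108.
\bibitem{JS1} Jian, W. and Song, J., Finite-time singularities of the K\"ahler-Ricci flow on Fano bundles, arXiv:2609.02878.
\bibitem{JS2} Jian, W. and Song, J., Finite-time singularities of the K\"ahler-Ricci flow on Fano bundles II, arXiv:2609.20513.
\bibitem{JS3} Jian, W. and Song, J., Type I estimates for the K\"ahler-Ricci flow I, arXiv:2609.39620.
\bibitem{JS4} Jian, W. and Song, J., Type I estimates for the K\"ahler-Ricci flow II, arXiv:2610.22941.
\bibitem{JST} Jian, W., Song, J. and Tian, G., Finite time singularities of the K\"ahler-Ricci flow, arXiv:2310.07945.
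\bibitem{LMZ} Li, C., Miao, M. and Zhang, K., The sharp volume gap for K\"ahler manifolds with positive Ricci curvature, arXiv:2608.08193.
\bibitem{P} Perelman, G., The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.
\bibitem{SSW} Song, J., Sz\'ekelyhidi, G. and Weinkove, B., The K\"ahler-Ricci flow on projective bundles, Int. Math. Res. Not. 2013, no. 2, 243-257.
\bibitem{ST} Song, J. and Tian, G., The K\"ahler-Ricci flow through singularities, Invent. Math. 207 (2017), 519-595.
\bibitem{SW} Song, J. and Weinkove, B., Contracting exceptional divisors by the K\"ahler-Ricci flow, Duke Math. J. 162 (2013), 367-415.
\bibitem{SZ} Sun, S. and Zhang, J., K\"ahler-Ricci shrinkers and Fano fibrations, arXiv:2410.09661.
\bibitem{TZ} Tian, G. and Zhang, Z., On the K\"ahler-Ricci flow on projective manifolds of general type, Chinese Ann. Math. Ser. B 27 (2006), 179-192.
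\bibitem{TZhu} Tian, G. and Zhu, X., A new holomorphic invariant and uniqueness of K\"ahler-Ricci solitons, Comment. Math. Helv. 77 (2002), 297-325.
\bibitem{WN} Witt Nystr\"om, D., Okounkov bodies and the K\"ahler geometry of projective manifolds, arXiv:1510.00510.
\bibitem{ZhJ} Zhang, J., Some uniform estimates for K\"ahler-Ricci shrinkers, arXiv:2608.30779.
\bibitem{ZhK} Zhang, K., On the optimal volume upper bound for K\"ahler manifolds with positive Ricci curvature (with an appendix by Y. Liu), arXiv:2001.04169.
\end{thebibliography}
\end{document}
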